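# Wolff's theorem for elliptic measure in arbitrary planar domains, with the sharp modulus of continuity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the elliptic measure of $\operatorname{div}(A\nabla\cdot)$ in an arbitrary planar domain is carried by a set of $\sigma$-finite length, provided that $A$ has a square-Dini modulus of continuity at the boundary. The matrix need not be symmetric. The condition is sharp: for every modulus that is not square-Dini there is a counterexample in a Reifenberg flat domain. The conclusion also holds, in every domain, for coefficients of bounded variation.

## 1. Introduction

A real measurable $2\times2$ matrix field $A$ is *elliptic* if, for some $\lambda\ge1$,
$$A\xi\cdot\xi\ge\lambda^{-1}|\xi|^2,\qquad |A\xi|\le\lambda|\xi|\qquad\text{a.e., for all }\xi\in\mathbb R^2 .$$
We write $D(x,r)$ for open discs and $D_r=D(0,r)$. For a bounded domain $\Omega$ and $p\in\Omega$, the elliptic measure $\omega=\omega^p_{\Omega,A}$ represents the value at $p$ of Perron solutions of $\operatorname{div}(A\nabla u)=0$. For unbounded $\Omega$, it is the increasing limit of the elliptic measures of $\Omega\cap D_R$ restricted to $D_R$. "Length" means $\mathcal H^1$.

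### Previous results

For $A=I$, Makarov [Mak] proved that $\dim\omega=1$ in simply connected domains, and Jones and Wolff [JW] proved that $\dim\omega\le1$ in all domains. Wolff [Wo] proved that $\omega$ is always carried by a set of $\sigma$-finite length. For general elliptic $A$, Sweezy [Sw] showed that $\dim\omega$ can be arbitrarily close to $2$.

The best positive results known to me for variable coefficients are the following; see also the recent account in [G2].

* Guillén-Mola, Prats and Tolsa [GPT] proved Wolff's conclusion when $A$ is Lipschitz and $\Omega$ is Reifenberg flat with small constant.
* Guillén-Mola [G1] proved that $\dim\omega\le1$ in every domain when $A\in C(\overline\Omega)$.
* In [G1], Wolff's conclusion is obtained in every domain for *symmetric matrices with constant determinant* in certain classes. These are Hölder, Dini mean oscillation, $W^{1,q}_{\rm loc}$ with $q>2\lambda^2/(\lambda^2+1)$, and matrices depending on one variable.

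### New results

A *modulus* is a continuous, concave, nondecreasing function $\theta$ on $[0,\infty)$ that vanishes only at $0$. It is *square-Dini* if
$$\int_0^1\theta(t)^2\,\frac{dt}t<\infty .$$
Below, $\operatorname{osc}$ denotes essential oscillation.

**Theorem 1.** *Let $\Omega\subset\mathbb R^2$ be any domain, let $A$ be elliptic in $\Omega$, and let $\theta$ be a square-Dini modulus. Put*
$$\Sigma=\Big\{x\in\partial\Omega:\ \operatorname*{osc}_{\Omega\cap D(x,r)}A=O(\theta(r))\ \text{ as }r\to0\Big\}.$$
*Then, for $\omega$-a.e. $x\in\Sigma$,*
$$\limsup_{r\to0}\frac{\omega(D(x,r))}{r}>0. \tag{1}$$
*In particular, if $\omega(\partial\Omega\setminus\Sigma)=0$, then $\omega$ is carried by a set of $\sigma$-finite length.*

**Theorem 2.** *Let $\Omega\subset\mathbb R^2$ be any domain and let $A\in BV_{\rm loc}(\mathbb R^2)$ be elliptic. Then (1) holds $\omega$-a.e., and $\omega$ is carried by a set of $\sigma$-finite length.*

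**Theorem 3.** *Let $\theta$ be a modulus that is not square-Dini, and let $0<\delta<1/2$. There are a bounded Jordan domain $\Omega$, which is $(\delta,r_0)$-Reifenberg flat for some $r_0>0$, and a symmetric matrix $A$ on $\mathbb R^2$ with*
$$\det A=1,\qquad |A-I|\le\delta,\qquad |A(x)-A(y)|\le\theta(|x-y|),$$
*such that every set of $\sigma$-finite length has elliptic measure zero.*

Thus **Wolff's theorem holds for all elliptic matrices with modulus of continuity $\theta$ if and only if $\theta$ is square-Dini.** For $\theta(t)\sim(\log\frac1t)^{-\gamma}$, it holds exactly when $\gamma>1/2$.

Theorems 1 and 2 each contain the theorem of [GPT] and remove its geometric hypothesis. They extend the Hölder, Dini and Sobolev cases of [G1] to rougher coefficients, with no condition on symmetry or determinant. They do not contain the mean oscillation and one-variable cases of [G1]. Theorem 3 shows that, for merely continuous $A$, the bound $\dim\omega\le1$ cannot be improved to $\sigma$-finite length.

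### Method

We do not use Wolff's theorem or his domain modification. For the Laplacian, the idea is as follows. Suppose that $\omega$ has uniformly vanishing density on a compact set $F$ of regular points, with $\omega(F)>0$. Then the Green function $u$ is $o(d)$, where $d=\operatorname{dist}(\cdot,F)$. Let $v$ be a positive harmonic function off $F$ that vanishes on $F$. For small $\kappa$, the function $(u-\kappa v)_+$ still has positive flux into $F$. On the set where it is positive,
$$|\nabla v|\lesssim v/d\lesssim u/d\to0 .$$
This is incompatible with the subharmonicity of $\log|\nabla v|$. For variable coefficients, $v$ will solve an equation with a regularized matrix.

The use of $\log|\nabla v|$ goes back to [Ca, JW, Wo], and variable-coefficient identities for it appear in [Al, GPT]. The flux comparison is in the spirit of Kato's inequality [BP] and of Naïm's comparison of Green functions [Na]. The square-Dini condition is familiar from the absolute continuity problem in smooth domains [FJK]. The example uses a quasiconformal change of variables, as in [CFK, Sw].

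## 2. Reduction to a local statement

We use the maximum principle, the Harnack and Caccioppoli inequalities, the De Giorgi–Nash–Moser estimate, and interior $C^{1,\alpha}$ estimates for Hölder coefficients [GT, Ch. 8]. We also use the following standard facts.

**(F1)** A nonconstant solution in a planar domain has nonzero gradient a.e. Indeed, it is locally the real part of a nonconstant quasiregular map [AIM, Ch. 16].

**(F2)** Let $\Omega$ be bounded, and let $g\ge0$ be its Green function for $A^T$ with pole $p$, extended by zero. Away from $p$, the function $g$ is bounded, belongs to $W^{1,2}$, and satisfies $\operatorname{div}(A^T\nabla g)=\omega$. It tends to zero at regular boundary points. The irregular points have capacity zero, and hence $\omega$-measure zero. See [DK] and [HKM, Ch. 6 and 9].

**(F3)** The Green function of a disc of radius $r$ satisfies $G(y,z)\le C(\lambda)\log(4r/|y-z|)$. See [KN, Appendix] and [DK].

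**(F4)** Let $\omega$ be a finite measure. The set where (1) holds has $\sigma$-finite length. If (1) fails $\omega$-a.e., then $\omega$ vanishes on all sets of $\sigma$-finite length [Mat, Theorem 6.9].

**Proposition 4.** *Let $A$ be elliptic on $\mathbb R^2$. Let $u\in W^{1,2}(D_1)$ satisfy $0\le u\le1$ and $\operatorname{div}(A\nabla u)=\mu$, where $\mu\ge0$ is a Radon measure. Let $F\subset D_{1/4}$ be compact and nonempty, and put $d=\operatorname{dist}(\cdot,F)$. Suppose that*
$$u\le\sigma(d)\,d\quad\text{a.e.}, \tag{2}$$
*where $\sigma$ is bounded and $\sigma(r)\to0$ as $r\to0$. Assume one of the following:*

* **(D)** *$\operatorname{osc}_{D(x,r)}A\le\theta(r)$ for all $x\in F$ and $r>0$, where $\theta$ is a square-Dini modulus;*
* **(V)** *$A\in BV(D_1)$.*

*Then $\mu(F)=0$.*

**Proof of Theorems 1 and 2, assuming Proposition 4.** By (F4), it suffices to prove (1). Suppose that it fails on a set of positive measure, contained in $\Sigma$ in the case of Theorem 1. If $\Omega$ is unbounded, the same is true for the component of $\Omega\cap D_R$ containing $p$, for large $R$. So we may assume that $\Omega$ is bounded.

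By Egorov's theorem, there is a compact set $F$ of regular boundary points such that $\omega(F)>0$ and
$$\sigma_0(r):=\sup_{x\in F,\ 0<t\le r}\frac{\omega(D(x,t))}{t}\longrightarrow0\qquad(r\to0).$$
We may assume that $F\subset D(x_0,R/4)$ for some $x_0$ and $R$ with $p\notin D(x_0,10R)$.

In the case of Theorem 1, we shrink $F$ so that, for a fixed $k$, we have $\operatorname{osc}_{\Omega\cap D(x,r)}A\le k\theta(r)$ for all $x\in F$ and $r>0$. Then $A$ has an essential limit $A_x$ from within $\Omega$ at each $x\in F$, and $|A_x-A_{x'}|\le k\theta(|x-x'|)$. For $y\notin\Omega$ define $A(y)=A_{\pi(y)}$, where $\pi(y)$ is a Borel choice of a nearest point of $F$. This changes neither $g$ nor $\omega$. Since $|\pi(y)-x|\le2|y-x|$ for $x\in F$, condition (D) holds with the modulus $4k\theta$.

Let $x\in F$ and $r\le3R$. Let $\tilde g$ be the $A^T$-solution in $D(x,2r)$ with the boundary values of $g$. Then $\tilde g\ge g$, and $\tilde g-g$ is the Green potential of $\omega$ in this disc. Average this identity over $D(x,\rho)$ and let $\rho\to0$. Since $g\to0$ at $x$, fact (F3) and the superharmonicity of $\log(1/|\cdot|)$ give
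$$\tilde g(x)\le C\int_{D(x,2r)}\log\frac{8r}{|x-z|}\,d\omega(z)\le Cr\sigma_0(2r).$$
By Harnack's inequality, $g\le Cr\sigma_0(2r)$ on $D(x,r)$. Hence $g\le Cd\,\sigma_0(4d)$ on $D(x_0,R)$.

After rescaling, Proposition 4 applies to $A^T$ and a constant multiple of $g$. It gives $\omega(F)=0$, a contradiction. ∎

Sections 3–5 prove Proposition 4.

## 3. An inequality for small powers of the gradient

We write $B_s=(B+B^T)/2$.

**Lemma 5.** *Let $U\subset\mathbb R^2$ be open, let $B\in W^{1,2}_{\rm loc}(U)\cap C^\alpha_{\rm loc}(U)$ be elliptic, and let $\operatorname{div}(B\nabla v)=0$ in $U$. For $0<\varepsilon\le1$ and $\delta>0$ put*
$$P=B_s^{1/2}\nabla v,\qquad \Phi=(\delta^2+|P|^2)^{\varepsilon/2}.$$
*Then $P$ and $\Phi$ are continuous and belong to $W^{1,2}_{\rm loc}(U)$. For every bounded, nonnegative $\eta\in W^{1,2}(U)$ with compact support,*
$$\int B\nabla\eta\cdot\nabla\Phi+c\int\eta\frac{|\nabla\Phi|^2}{\Phi}\le C\int\eta|\nabla B||\nabla\Phi|+C\varepsilon\int\Phi\big(|\nabla B||\nabla\eta|+\eta|\nabla B|^2\big). \tag{3}$$
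*The constants $c,C>0$ depend only on $\lambda$.*

**Proof.** By the interior $C^{1,\alpha}$ estimate, $\nabla v$ is continuous. Hence $|\nabla B||\nabla v|\in L^2_{\rm loc}$, and difference quotients give $v\in W^{2,2}_{\rm loc}$.

Let $R$ be the rotation by $\pi/2$. Write $B=B_s+bR$, $M=B_s^{1/2}$ and $a=\det M$. The equation gives $\operatorname{tr}(M\,D^2v\,M)=O(|\nabla B||P|)$. Therefore
$$(DP)M=T+O(|\nabla B||P|),$$
where $T$ is symmetric and trace-free. In particular $TR=-RT$.

Where $P\ne0$, set
$$X=\nabla\log|P|=\frac{(DP)^TP}{|P|^2},\qquad Y=\nabla\arg P=\frac{(DP)^TRP}{|P|^2}.$$
On $\{P=0\}$, where $DP=0$ a.e., set $X=Y=0$. On $\{P\neq0\}$, both $MX$ and $RMY$ equal $TP/|P|^2+O(|\nabla B|)$. Since $MRM=aR$, we obtain
$$B_sX=aRY+O(|\nabla B|). \tag{4}$$

Let $\tau=|P|^2/(\delta^2+|P|^2)$, and put
$$\Phi_1=\varepsilon\tau\Phi,\qquad \Phi_2=\big(\varepsilon^2\tau^2+2\varepsilon\tau(1-\tau)\big)\Phi .$$
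Then
$$\nabla\Phi=\Phi_1X,\qquad\nabla\Phi_1=\Phi_2X,\qquad \Phi_1\le\varepsilon\Phi,\qquad \Phi_1^2/\Phi\le\Phi_2\le2\varepsilon\Phi. \tag{5}$$
In the sense of distributions,
$$\operatorname{div}(\Phi_1RY)=\Phi_2\,X\cdot RY. \tag{6}$$
To see this, note that
$$\Phi_1Y=\frac{\Phi_1}{|P|^2}(P_1\nabla P_2-P_2\nabla P_1),\qquad \Phi_2X\cdot RY=-\frac{\Phi_2}{|P|^2}\det DP,$$
and that $\Phi_1/|P|^2$ and $\Phi_2/|P|^2$ are smooth functions of $P\in\mathbb R^2$. So (6) holds for every smooth map $P$ by differentiation, and for our $P$ by mollification.

Now split
$$\int B\nabla\eta\cdot\nabla\Phi=\int\Phi_1\nabla\eta\cdot B_sX-\int b\,\nabla\eta\cdot R\nabla\Phi .$$
Since $R\nabla\Phi$ is divergence-free,
$$-\int b\,\nabla\eta\cdot R\nabla\Phi=\int\eta\,\nabla b\cdot R\nabla\Phi\le C\int\eta|\nabla B||\nabla\Phi| .$$
For the other term, use (4), write $a\nabla\eta=\nabla(a\eta)-\eta\nabla a$, and test (6) with $a\eta$. This gives
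$$\int\Phi_1\nabla\eta\cdot B_sX\le-\int\eta\,\Phi_2\,aX\cdot RY+C\int\Phi_1|\nabla B|\big(\eta|Y|+|\nabla\eta|\big).$$
By (4), we have $aX\cdot RY\ge c|X|^2-C|\nabla B|^2$ and $|Y|\le C(|X|+|\nabla B|)$. Together with (5), these bounds prove (3). ∎

## 4. Regularizing the matrix

Assume the hypotheses of Proposition 4.

### Potentials

Let $U$ be the component of $D_1\setminus F$ containing $D_1\setminus D_{1/4}$, and put $U'=U\cap D_{3/4}$. Fix $\zeta\in C_c^\infty(D_{3/4})$ with $0\le\zeta\le1$ and $\zeta=1$ on $D_{1/2}$.

The *potential* of an elliptic matrix on $U$ is the solution $z$ of the corresponding equation in $U$ with $z-(1-\zeta)\in W_0^{1,2}(U)$. We extend it by zero to $D_1\setminus U$. Then $z\in W^{1,2}(D_1)$ and $0<z\le1$ in $U$. Also, $z$ is bounded below by a positive constant on $D_1\setminus D_{1/2}$.

Let $w$ be the potential of $A$. It is a solution in all of $D_1\setminus F$. For $\tau>0$, the function $(u-w-\tau)_+$ vanishes near $F$ and is at most $1-w$, so it belongs to $W_0^{1,2}(D_1\setminus F)$. Testing the subsolution $u-w$ with it shows that it vanishes. Hence
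$$u\le w\quad\text{a.e. in }D_1 .$$

Let $v$ be the potential of an elliptic matrix $B$, to be chosen below, and put
$$\Gamma=|\nabla u|+|\nabla v|+|\nabla w|\in L^2(D_1).$$
There is a constant $C_0$ such that
$$\int_{D_{3/4}\cap\{z<t\}}|\nabla z|^2\le C_0t\qquad(t>0,\ z\in\{u,v,w\}). \tag{7}$$
This follows by testing the equation or inequality for $z$ with $\zeta_1\min(z,t)$, where $0\le\zeta_1\in C_c^\infty(D_1)$ equals $1$ on $D_{3/4}$.

For $0<\kappa<1/2$ define
$$S=\{y\in U':\ u>\kappa(v+w)\}.$$
Almost everywhere on $S$,
$$u\le w,\qquad v+w\le u/\kappa\le\sigma(d)\,d/\kappa. \tag{8}$$
In Sections 4 and 5, implicit constants may depend on the fixed data and on $\kappa$. The constant $C_0$ does not depend on $\kappa$.

**Lemma 6.** *There is an elliptic $B\in W^{1,2}_{\rm loc}(U)\cap C^\alpha_{\rm loc}(U)$, for some $\alpha>0$, such that for every $\kappa$,*
$$\int_S\Big(|A-B|^2\frac{\Gamma^2}{w}+|\nabla B|\,\Gamma+w|\nabla B|^2\Big)<\infty, \tag{9}$$
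*and*
$$|\nabla v|\lesssim v\,(d^{-1}+w^{-1/4})\quad\text{in }U'. \tag{10}$$

For the proof, cover $U'$ by discs $Q=D(y_Q,r_Q)$, with $y_Q\in U'$ and $r_Q=d(y_Q)/100$, such that the discs $2Q$ have bounded overlap. Note that $8Q\subset U$. Put $w_Q=w(y_Q)$. If $Q\cap S$ has positive area, then (8) and the Harnack and Caccioppoli inequalities give
$$w\approx w_Q\ \text{ and }\ u+v\lesssim w_Q\ \text{ on }2Q,\qquad w_Q\lesssim r_Q,\qquad\int_Q\Gamma^2\lesssim w_Q^2. \tag{11}$$
Let $\varphi_r$ be a standard nonnegative mollifier supported in $D_r$. Averaging preserves the ellipticity constant.

### Proof of Lemma 6 in case (D)

For $n\ge0$ put
$$t_n=e^{-2^n},\qquad r_n=t_n^{1/8},\qquad A_n=A*\varphi_{r_n}.$$
Define $\mathcal A(y,t)=A_0(y)$ for $t_0\le t\le1$. For $t_{n+1}\le t\le t_n$, define
$$\mathcal A(y,t)=(1-\tau)A_n(y)+\tau A_{n+1}(y),\qquad\tau=\log_2\log(1/t)-n .$$
In this range, $t^{1/4}\le r_{n+1}\le r_n\le t^{1/16}$. By (D), the oscillation of $A$ on $D(y,r_n)$ is at most $\theta(d(y)+r_n)$. Consequently
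$$|\mathcal A-A|\le\theta(d+t^{1/16}),\qquad|\nabla_y\mathcal A|\lesssim t^{-1/4},\qquad|\partial_t\mathcal A|\lesssim\frac{\theta(d+t^{1/16})}{t\log(e/t)}. \tag{12}$$
The logarithm in the last bound comes from the doubly exponential scales. It is what makes the square-Dini condition sufficient.

Set $B(y)=\mathcal A(y,w(y))$. Since $w$ is positive and locally Hölder continuous in $U$, the matrix $B$ has the required local regularity. With $\vartheta=\theta(d+w^{1/16})$ and $\ell=\log(e/w)$, we have
$$|A-B|\le\vartheta,\qquad|\nabla B|\lesssim w^{-1/4}+\frac{\vartheta\,\Gamma}{w\ell}. \tag{13}$$

Consider the measure $dm=\mathbf 1_S\,\Gamma^2w^{-1}\,dy$. By (7) and (8),
$$m(\{2^{-j-1}<w\le2^{-j}\})\lesssim1\qquad(j\ge0).$$
Thus $\int(\ell^{-2}+w^{1/2})\,dm<\infty$. By (11),
$$m(\{w<d^2\})\lesssim\sum_{Q:\ w_Q\lesssim r_Q^2}w_Q\lesssim\sum_Qr_Q^2<\infty .$$
The function $\vartheta$ is bounded, and $\vartheta\le2\theta(w^{1/16})$ on $\{w\ge d^2\}$. Hence
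$$\int\vartheta^2\,dm\lesssim1+\sum_{j\ge0}\theta(2^{-j/16})^2<\infty .$$

This controls the first term in (9). By (13) and Cauchy–Schwarz, the other two terms satisfy
$$\int_S|\nabla B|\,\Gamma\lesssim\Big(\int w^{1/2}dm\Big)^{1/2}+\Big(\int\vartheta^2dm\Big)^{1/2}\Big(\int\ell^{-2}dm\Big)^{1/2}<\infty,$$
$$\int_Sw|\nabla B|^2\lesssim1+\int\vartheta^2dm<\infty .$$

For (10), fix $y\in U'$ and put $\rho=\min(d(y),w(y)^{1/4})/100$. On $D(y,\rho)$ we have $w\approx w(y)$ and $[\log w]_{C^\alpha}\lesssim\rho^{-\alpha}$, with $\alpha=\alpha(\lambda)$. By (12), $[B]_{C^\alpha}\lesssim\rho^{-\alpha}$ on this disc. The rescaled interior gradient estimate and Harnack's inequality give $|\nabla v(y)|\lesssim v(y)/\rho$. ∎

### Proof of Lemma 6 in case (V)

We begin with a local estimate. Let $A^0$ be a constant elliptic matrix, and let $z$ be an $A$-solution in $D_2$ with $|z|\le1$. We claim that
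$$\int_{D_1}|A-A^0|^2|\nabla z|^2\le C(\lambda)\,\nu,\qquad\text{where }\nu=\|A-A^0\|_{L^2(D_2)}\lesssim1. \tag{14}$$

Put $V=\mathbf 1_{D_{3/2}}(A^0-A)\nabla z$. By Caccioppoli's inequality, $\|V\|_1\lesssim\nu$ and $\|V\|_2\lesssim1$. Hence $\|V\|_{4/3}\lesssim\nu^{1/2}$. Let $z_1$ be the solution of $\operatorname{div}(A^0\nabla z_1)=\operatorname{div}V$ given by convolution with the gradient of the fundamental solution. This kernel is $O(1/|y|)$, so Young's inequality gives $\|z_1\|_{L^2(D_2)}\lesssim\nu^{1/2}$.

The function $z_0=z-z_1$ is an $A^0$-solution in $D_{3/2}$, so $|\nabla z_0|\lesssim1$ on $D_{5/4}$. Moreover,
$$\operatorname{div}(A\nabla z_1)=\operatorname{div}\big((A^0-A)\nabla z_0\big)\quad\text{in }D_{3/2}.$$
Caccioppoli's inequality now gives $\|\nabla z_1\|_{L^2(D_1)}\lesssim\nu^{1/2}$. These bounds on $\nabla z_0$ and $\nabla z_1$ prove (14).

Define $B(y)=(A*\varphi_{d(y)/200})(y)$. Then $|\nabla B|\lesssim1/d$. Hence $|\nabla v|\lesssim v/d$ on every $Q$, which gives (10).

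Let $A_Q$ be the mean of $A$ on $2Q$, and put $\nu_Q=r_Q^{-1}\|A-A_Q\|_{L^2(2Q)}\lesssim1$. On $Q$ we have
$$|B-A_Q|+r_Q|\nabla B|\lesssim\nu_Q .$$
The planar Sobolev–Poincaré inequality for $BV$ functions gives $r_Q\nu_Q\lesssim|DA|(2Q)$.

Suppose that $Q\cap S$ has positive area. By (11),
$$\int_Q\Big(|B-A_Q|^2\frac{\Gamma^2}w+|\nabla B|\,\Gamma+w|\nabla B|^2\Big)\lesssim w_Q\nu_Q .$$
Let $\tilde u$ be the $A$-solution in $2Q$ with the boundary values of $u$. Then $0\le u\le\tilde u\lesssim w_Q$, and testing with $\tilde u-u$ gives
$$\int_{2Q}|\nabla(\tilde u-u)|^2\lesssim w_Q\,\mu(2Q).$$
Apply the rescaled estimate (14) to $w$ and $\tilde u$, and use $|\nabla v|\lesssim w_Q/r_Q$ on $Q$. We obtain
$$\int_Q|A-A_Q|^2\frac{\Gamma^2}w\lesssim w_Q\nu_Q+\mu(2Q).$$
Since $w_Q\lesssim r_Q$, the contribution of $Q$ to (9) is at most $C(|DA|+\mu)(2Q)$. The discs $2Q$ lie in $D_{7/8}$ and have bounded overlap, so (9) follows. ∎

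## 5. Proof of Proposition 4

Suppose that $\mu(F)>0$. Fix $B$ and $v$ as in Lemma 6. Then fix $\kappa$ so small that
$$c_0:=\frac{\mu(F)}{32\lambda^4}-16\lambda^3C_0\kappa>0 .$$
Put $f=\mathbf 1_S|A-B|^2\Gamma^2/w$, which is integrable by (9). Integrals and norms in this section are over $U'$, unless another set is indicated.

### Step 1. A vector field with almost nonnegative divergence

Let $h\in C^{1,1}(\mathbb R)$ vanish on $(-\infty,\kappa]$ and satisfy $h''=\kappa^{-1}\mathbf 1_{(\kappa,2\kappa)}$. Put $k(s)=h(s)-sh'(s)$. Then $k$ is bounded, $k'=-sh''$, and
$$s-2\kappa\le h\le s_+,\qquad0\le h'\le1,\qquad(h')^2\le2h/\kappa,\qquad|k(s)|\le h'(s)\ \text{ for }s\le1 .$$
In $U$ define
$$s=\frac{u-\kappa v}{w}\le1,\qquad H=w\,h(s),\qquad J=h'(s)\,(A\nabla u-\kappa B\nabla v)+k(s)A\nabla w .$$

Extend $H$ by zero to $D_1\setminus U$. It is a Lipschitz function of the pair $(u-\kappa v,w)$, so $H\in W^{1,2}(D_1)$. In $U$,
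$$\nabla H=h'(s)(\nabla u-\kappa\nabla v)+k(s)\nabla w,\qquad J-B\nabla H=(A-B)\big(h'(s)\nabla u+k(s)\nabla w\big).$$
Both $H$ and $J$ vanish on $U'\setminus S$. In $U'$ we have
$$0\le H\le u\le w,\qquad|\nabla H|+|J|\lesssim\mathbf 1_S\Gamma,\qquad|J-B\nabla H|\lesssim\sqrt{fH}. \tag{15}$$

Let $\psi\in W^{1,2}$ be bounded, nonnegative and compactly supported in $U'$. Test the inequality for $u$ and the equation for $v$ with $h'(s)\psi$. Test the equation for $w$ with $k(s)\psi$. This gives
$$\begin{aligned}\int J\cdot\nabla\psi&\le-\int\psi\,h''(s)\,\nabla s\cdot(A\nabla u-\kappa B\nabla v-sA\nabla w)\\&=-\int\psi\,h''(s)\,\nabla s\cdot\big(wA\nabla s+\kappa(A-B)\nabla v\big).\end{aligned}$$
By ellipticity and Young's inequality,
$$\int J\cdot\nabla\psi\le C\int f\psi. \tag{16}$$

### Step 2. The flux of $J$ into $F$ is positive

Define
$$N=H+2\kappa(v+w),\qquad\chi_t=\min\{1,(N/t-1)_+\},\qquad L_t=\{t<N<2t\}.$$
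Since $h(s)\ge s-2\kappa$, we have $N\ge u$. On $S$ we also have $N\le3u$.

We consider only $t$ so small that $\{N<2t\}\subset D_{1/2}$. On $L_t$ we have $u<2t$ and $v+w<t/\kappa$. So (7) gives $\int_{L_t}\Gamma^2\lesssim t$. Consequently, uniformly in $t$,
$$\int H|\nabla\chi_t|^2+\int|J||\nabla\chi_t|\lesssim1. \tag{17}$$
We claim that
$$\liminf_{t\to0}\int J\cdot\nabla(\chi_t^2)\ge c_0. \tag{18}$$

Put $\phi=1-\chi_t^2$, which vanishes outside $D_{1/2}$. Then
$$0\le\zeta-\phi^2=\zeta(1-\phi^2)\le2\zeta N/t\lesssim\zeta(v+w)/t .$$
Since $\zeta(v+w)\in W_0^{1,2}(U)$, it follows that $\zeta-\phi^2\in W^{1,2}_0(U)$. Choose $\psi_j\in C_c^\infty(U)$ converging to $\zeta-\phi^2$. The nonnegative Lipschitz functions $(\zeta-\psi_j)_+$ equal $1$ on $F$ and converge to $\phi^2$ in $W_0^{1,2}(D_1)$. Therefore
$$\mu(F)\le-\int A\nabla u\cdot\nabla(\phi^2)\le2\lambda\|\phi\nabla u\|_2\|\nabla\phi\|_2 .$$
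Testing the inequality for $u$ with $u\phi^2$ gives
$$\|\phi\nabla u\|_2\le2\lambda^2\|u\nabla\phi\|_2\le4\lambda^2t\|\nabla\phi\|_2 .$$
Hence
$$\mu(F)\le8\lambda^3t\|\nabla\phi\|_2^2\le\frac{32\lambda^3}{t}\int_{L_t}\chi_t|\nabla N|^2. \tag{19}$$

Next, since $H=N-2\kappa(v+w)$,
$$B\nabla H\cdot\nabla N\ge\frac{|\nabla N|^2}{2\lambda}-2\lambda^3\kappa^2|\nabla(v+w)|^2 .$$
By (7), $\int_{L_t}|\nabla(v+w)|^2\le4C_0t/\kappa$. Together with (19), this yields
$$\int B\nabla H\cdot\nabla(\chi_t^2)=\frac2t\int_{L_t}\chi_t\,B\nabla H\cdot\nabla N\ge c_0 .$$
By (15) and (17), replacing $B\nabla H$ with $J$ changes the left side by at most $C(\int_{L_t}f)^{1/2}$. This tends to zero by dominated convergence, and (18) follows.

In particular, $S\cap L_t$ has positive area for all small $t$. On this set $0<v<t/\kappa$, so $v$ is not constant in $U$. By (F1), $\nabla v\ne0$ a.e. in $U$.

### Step 3. The test function

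By (8) and (10),
$$|\nabla v|\lesssim\sigma(d)+w^{3/4}\quad\text{a.e. on }S.$$
For each $d_0>0$, the set $U\cap\overline{D_{3/4}}\cap\{d\ge d_0\}$ is compact in $U$, so $w$ has a positive lower bound on it. Since $w<t/\kappa$ on $L_t$, it follows that $d\to0$ uniformly on $L_t$ as $t\to0$. Thus $\nabla v$ is essentially bounded on $S$, and
$$\operatorname*{ess\,sup}_{S\cap L_t}|\nabla v|\longrightarrow0\qquad(t\to0).$$

Choose a constant $K$ so that $P=K^{-1}B_s^{1/2}\nabla v$ satisfies $|P|\le1/2$ a.e. on $S$. For $0<\varepsilon\le1/2$ put
$$\Phi_\varepsilon=(\varepsilon^{2/\varepsilon}+|P|^2)^{\varepsilon/2},\qquad\Psi_\varepsilon=1-\Phi_\varepsilon,\qquad G_\varepsilon=\zeta\sqrt H\,|\nabla\Phi_\varepsilon| .$$
Almost everywhere on $S$,
$$|P|^\varepsilon\le\Phi_\varepsilon\le\min\{1,\varepsilon+|P|^\varepsilon\},\qquad|\nabla\Phi_\varepsilon|\le\varepsilon|DP|/|P| .$$
Since $P\neq0$ a.e., we deduce that
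$$0\le\Psi_\varepsilon\le1,\qquad\Psi_\varepsilon\to0\ \text{ and }\ G_\varepsilon\to0\quad\text{a.e. on }S\text{ as }\varepsilon\to0. \tag{20}$$

From now on, constants are independent of $t$ and $\varepsilon$. Put
$$I_{t,\varepsilon}=\int\Psi_\varepsilon\,J\cdot\nabla(\chi_t^2).$$
For fixed $\varepsilon$ we have $\Phi_\varepsilon\le\varepsilon+o(1)$ on $S\cap L_t$ as $t\to0$. Hence (17) and (18) give
$$|I_{t,\varepsilon}|\le C,\qquad\liminf_{t\to0}I_{t,\varepsilon}\ge c_0-C\varepsilon. \tag{21}$$

### Step 4. The contradiction

Let $\xi=\zeta\chi_t$. Since $N\le3u\lesssim d$ on $S$, there is $c_1>0$ such that $\xi=0$ a.e. on $S\cap\{d<c_1t\}$.

Let $\psi$ be the product of $\xi^2(\Psi_\varepsilon)_+$ with a Lipschitz cutoff that is $0$ on $\{d\le c_1t/2\}$ and $1$ on $\{d\ge c_1t\}$. Then $\psi$ is admissible in (16). It agrees with $\xi^2\Psi_\varepsilon$ a.e. on $S$, so their gradients also agree a.e. on $S$. Since $J$ and $f$ vanish off $S$, and $\zeta=1$ on $L_t$, we get
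$$I_{t,\varepsilon}\le C\int_S\Psi_\varepsilon(f+\Gamma)+\int\xi^2J\cdot\nabla\Phi_\varepsilon. \tag{22}$$

The function $\eta=\xi^2H$ is bounded and has compact support in $U$. Both $\eta$ and $\nabla\eta$ vanish a.e. off $S$. By (15),
$$\int\xi^2J\cdot\nabla\Phi_\varepsilon\le\int B\nabla\eta\cdot\nabla\Phi_\varepsilon+C\int\chi_tG_\varepsilon\big(\sqrt f+\sqrt H|\nabla\xi|\big). \tag{23}$$
By (9), (15) and (17),
$$\int\big(|\nabla B||\nabla\eta|+\eta|\nabla B|^2\big)\lesssim\int_S\big(|\nabla B|\Gamma+w|\nabla B|^2\big)+\int H|\nabla\xi|^2\lesssim1 .$$
Apply Lemma 5 to $v/K$, with $\delta=\varepsilon^{1/\varepsilon}$. Since $\Phi_\varepsilon\le1$ on $S$, it gives
$$\int B\nabla\eta\cdot\nabla\Phi_\varepsilon\le-c\|\chi_tG_\varepsilon\|_2^2+C\int\chi_tG_\varepsilon\sqrt H|\nabla B|+C\varepsilon. \tag{24}$$

Put $W=\sqrt f+\sqrt H(|\nabla B|+|\nabla\zeta|)$. This function does not depend on $t$ or $\varepsilon$, and it belongs to $L^2(U')$ by (9). Combining (22)–(24), we obtain
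$$I_{t,\varepsilon}+c\|\chi_tG_\varepsilon\|_2^2\le C\int_S\Psi_\varepsilon(f+\Gamma)+C\int\chi_tG_\varepsilon\big(W+\sqrt H|\nabla\chi_t|\big)+C\varepsilon. \tag{25}$$

The norm $\|\chi_tG_\varepsilon\|_2$ is finite because $\eta$ has compact support in $U$. By (17), (21) and Cauchy–Schwarz, inequality (25) implies $\|\chi_tG_\varepsilon\|_2\le C$. Since $\chi_t\uparrow1$ in $U$ as $t\downarrow0$,
$$\sup_\varepsilon\|G_\varepsilon\|_2<\infty. \tag{26}$$
For fixed $\varepsilon$, it follows from (17) and (26) that
$$\int\chi_tG_\varepsilon\sqrt H|\nabla\chi_t|\lesssim\|G_\varepsilon\|_{L^2(L_t)}\longrightarrow0\qquad(t\to0).$$
Letting $t\to0$ in (25) and using (21), we find
$$c_0\le C\int_S\Psi_\varepsilon(f+\Gamma)+C\int G_\varepsilon W+C\varepsilon .$$

Now let $\varepsilon\to0$. The first integral tends to zero by (20) and dominated convergence. By (20) and (26), $G_\varepsilon\to0$ weakly in $L^2$, so the second integral also tends to zero. Thus $c_0\le0$, a contradiction. This proves Proposition 4, and with it Theorems 1 and 2. ∎

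## 6. Sharpness: proof of Theorem 3

The notation in this section is independent of Sections 3–5. We identify $\mathbb R^2$ with $\mathbb C$. Implicit constants are absolute.

### Step 1. A complex Riesz product

Let $\varepsilon>0$ be small, depending on $\theta$ and $\delta$. Put
$$a_n=\varepsilon\theta(4^{-n})\quad(n\ge0),\qquad\beta_n=a_n-a_{n-1}/4\quad(n\ge1).$$
We assume that $a_0\le1$. By concavity, $0\le\beta_n\le a_n$. Also
$$\sum_{j=1}^n4^j\beta_j=4^na_n-a_0. \tag{27}$$
If $(\beta_n)$ were in $\ell^2$, then (27) and Young's inequality would put $(a_n)$ in $\ell^2$. Since $\theta$ is not square-Dini, we conclude that $\sum\beta_n^2=\infty$.

Define
$$P_0=1,\qquad P_n(x)=\prod_{j=1}^n\big(1+i\beta_j\cos4^jx\big).$$
Then $1\le|P_n|\le2^{n/2}$, and
$$|P_n(x)|\to\infty\quad\text{for a.e. }x. \tag{28}$$
Indeed, otherwise $\sum\beta_j^2\cos^24^jx$ would be bounded on a set $E\subset[0,2\pi]$ of positive measure. By the Riemann–Lebesgue lemma, $\int_E\cos^24^jx\,dx\to|E|/2$. Integrating over $E$ would then give $\sum\beta_j^2<\infty$.

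Logarithmic differentiation and (27) give
$$|P_n^{(l)}|\lesssim a_n4^{ln}|P_n|\qquad(l=1,2). \tag{29}$$
The increment of $\log|P_n|$ over an interval of length $|h|$ is at most $\sum_{j\le n}\min(1,4^j|h|)$ in absolute value. Hence
$$|P_n(x+h)|\lesssim(1+4^n|h|)^C|P_n(x)|. \tag{30}$$

The frequencies $m$ of $P_n-P_{n-1}=i\beta_nP_{n-1}\cos4^nx$ satisfy $\frac234^n\le|m|\le\frac434^n$. Let $q_n$ be its periodic primitive with mean zero. Fix a Schwartz function $k$ with $\hat k(\xi)=1/(i\xi)$ for $\frac23\le|\xi|\le\frac43$. Then
$$q_n(x)=\int_{\mathbb R}k(4^nh)\,q_n'(x-h)\,dh .$$
Using (30) for $l=0$, and (29) with the Leibniz rule for $l\ge1$, we obtain
$$|q_n^{(l)}|\lesssim a_n4^{(l-1)n}|P_{n-1}|\qquad(l=0,1,2,3). \tag{31}$$

### Step 2. A quasiconformal map

Fix $\chi\in C_c^\infty(-4,4)$ with $\chi=1$ on $[-1,1]$. For $z=x+iy$ put
$$f(z)=z+\sum_{n\ge1}\chi(4^ny)\big(q_n(x)+iyq_n'(x)\big).$$
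By (31), the series converges uniformly. The function $f(z)-z$ is continuous, bounded and $2\pi$-periodic, and it vanishes for $|y|\ge1$. Off $\mathbb R$, the map $f$ is smooth.

In the strips $4^{-n}\le|y|\le4^{1-n}$,
$$f(z)=\gamma_{n-1}(x)+iyP_{n-1}(x)+\chi(4^ny)\big(q_n(x)+iyq_n'(x)\big),\qquad\gamma_{n-1}'=P_{n-1}.$$
By (29), (31) and $a_{n-1}\le4a_n$, in these strips
$$f_x=P_{n-1}\,(1+O(a_n)),\qquad f_y=iP_{n-1}\,(1+O(a_n)),\qquad|D^2f|\lesssim4^na_n|P_{n-1}|. \tag{32}$$
In particular $|Df|\lesssim1+|y|^{-1/4}$, so $f\in W^{1,2}_{\rm loc}$. For small $a_0$, the map $f$ is $K$-quasiregular with $K=1+O(a_0)\le2$.

By Stoïlow factorization [AIM, Ch. 5], $f$ is an entire function composed with a quasiconformal homeomorphism of $\mathbb C$. The entire function is a polynomial, since $f(z)-z$ is bounded. It has degree one, since points with large imaginary part have exactly one preimage under $f$. Thus $f$ is a $K$-quasiconformal homeomorphism, and hence is quasisymmetric [AIM, Ch. 3].

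By (32),
$$|f(x\pm i4^{1-n})-f(x\pm i4^{-n})|\approx4^{-n}|P_{n-1}(x)| .$$
Quasisymmetry therefore gives
$$\operatorname{dist}(f(x+iy),f(\mathbb R))\approx|f(x+h)-f(x)|\approx4^{-n}|P_{n-1}(x)| \tag{33}$$
for all real $y,h$ with $|y|,|h|\in[4^{-n},4^{1-n}]$.

### Step 3. The matrix

Define
$$A_*=\frac{Df\,Df^T}{\det Df}\circ f^{-1}\quad\text{off }f(\mathbb R),\qquad A_*=I\quad\text{on }f(\mathbb R).$$
Let $\rho=\operatorname{dist}(\cdot,f(\mathbb R))$. At the image of a point in the $n$-th strips, (32) and (33) give
$$|A_*-I|\lesssim a_n,\qquad|\nabla A_*|\lesssim\frac{4^na_n}{|P_{n-1}|}\approx\frac{a_n}\rho,\qquad\rho\gtrsim4^{-n}.$$
Also $A_*(z)=I$ for $|\operatorname{Im}z|\ge1$. Hence, off $f(\mathbb R)$,
$$|A_*-I|+\rho|\nabla A_*|\lesssim\varepsilon\theta(\rho).$$

Let $r=|z-z'|$. If $r\ge\rho(z)/2$, compare both $A_*(z)$ and $A_*(z')$ with $I$. Otherwise, integrate the gradient along the segment from $z$ to $z'$, and use that $\theta(t)/t$ is nonincreasing. In both cases,
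$$|A_*(z)-A_*(z')|\lesssim\varepsilon\theta(r). \tag{34}$$

To obtain a bounded domain, define $\tilde f(e^{iz})=e^{if(z)}$ and $\tilde f(0)=0$. This is a $K$-quasiconformal homeomorphism of $\mathbb C$. It is the identity outside the annulus $\{e^{-1}<|z|<e\}$. Put
$$\Omega=\tilde f(D_1),\qquad A=\frac{D\tilde f\,D\tilde f^T}{\det D\tilde f}\circ\tilde f^{-1}\ \text{ off }\partial\Omega,\qquad A=I\ \text{ on }\partial\Omega .$$
Then $A$ is symmetric, $\det A=1$, and $A=I$ outside the annulus. Moreover
$$A(e^{iz})=R_zA_*(z)R_z^T,$$
where $R_z$ is the rotation by $\operatorname{Re}z+\pi/2$.

It follows that $|A-I|\lesssim a_0$. By (34), the modulus of continuity of $A$ is at most
$$C\varepsilon\theta(r)+Ca_0\min(r,1)\lesssim\varepsilon\theta(r).$$
For small $\varepsilon$, the matrix $A$ therefore has all the stated properties.

### Step 4. Flatness

If $K$ is close enough to $1$, depending on $\delta$, then the image of $D_1$ under any $K$-quasiconformal map of $\mathbb C$ is $(\delta,r_0)$-Reifenberg flat for some $r_0>0$. We recall the standard compactness argument.

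Otherwise there would be $K_j$-quasiconformal maps, with $K_j\to1$, for which flatness fails at arbitrarily small scales. Choose a bad disc for each map so that the diameters of the preimages tend to zero. Rescale each bad disc and its preimage to unit size. Along a subsequence, the normalized maps and their inverses converge locally uniformly to similarities, and the rescaled copies of $D_1$ converge to a half-plane. This contradicts the failure of flatness.

### Step 5. The elliptic measure

By a change of variables, $u$ solves $\operatorname{div}(A\nabla u)=0$ in $\Omega$ if and only if $u\circ\tilde f$ is harmonic in $D_1$. Thus $\omega=\omega^0_{\Omega,A}$ is the image under $\tilde f$ of normalized arc length on the unit circle.

By (28) and (33), for a.e. $x$,
$$\frac{|f(x+h)-f(x)|}{|h|}\longrightarrow\infty\qquad(h\to0,\ h\in\mathbb R).$$
For such $x$, the preimage of $D(\tilde f(e^{ix}),r)\cap\partial\Omega$ lies in an arc of length $o(r)$. Hence $\omega(D(z,r))/r\to0$ for $\omega$-a.e. $z$. By (F4), $\omega$ vanishes on every set of $\sigma$-finite length. By Harnack's inequality, the same holds for every pole. ∎
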